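\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsfonts,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\eps}{\varepsilon}

\title[SYZ fibrations for arbitrary K\"ahler forms]
{On the Existence of SYZ Fibrations of Log Calabi--Yau Surfaces with Arbitrary K\"ahler Forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $Y$ be a rational surface and $D$ a smooth or nodal anti-canonical curve. We prove that $Y\setminus D$ admits a special Lagrangian fibration for every K\"ahler form on $Y$, which settles Auroux's existence conjecture for these surfaces. The method also gives special Lagrangian fibrations on K3 surfaces without the Ricci-flat condition, and on open subsets of log Calabi--Yau threefolds.
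\end{abstract}
\maketitle

\section{Introduction}

Mirror symmetry exchanges the symplectic and complex geometry of two Calabi--Yau manifolds. The explanation offered by Strominger--Yau--Zaslow \cite{SYZ} is that the two manifolds carry dual fibrations by special Lagrangian tori. Such fibrations are hard to find. In higher dimensions, the general results concern a region of almost full volume in a degenerating family (see \cite{Li}) and do not reach the singular fibres.

Auroux \cite{A1,A2} extended this picture to a compact K\"ahler manifold $(Y,\omega)$ with an anti-canonical divisor $D$. The complement $X=Y\setminus D$ has a holomorphic volume form $\Omega$ with poles along $D$. The mirror should be built from the tori in $X$ on which $\omega$ and $\im\Omega$ vanish, and its superpotential should count the holomorphic discs which cross $D$, weighted by their areas. Here $\omega$ is a smooth form on $Y$, so that these areas are finite, and it is not required to be Ricci-flat. For surfaces, the geometric premise of this program is the following.

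\begin{conj}[Auroux]\label{conj}
Let $(Y,\omega)$ be a rational K\"ahler surface and $D$ a smooth or nodal anti-canonical curve. Then, for a suitable phase of $\Omega$, the complement $Y\setminus D$ admits a special Lagrangian torus fibration over a disc. The fibres near the smooth part of $D$ are circle bundles over special Lagrangian circles in $D$.
\end{conj}

We refer to \cite[Conjectures 1.1 and 7.3]{A1} for the general proposal, and to \cite[Conjectures 2.9 and 2.10]{A2} for the cases of a smooth plane cubic and of a fibre of a rational elliptic surface.

Two methods have been available. The first is reduction by a circle action preserving $\omega$ and $\Omega$, as in Goldstein \cite{Go1}, Gross \cite{Gr} and Auroux \cite{A1}. Most pairs have no such action, for instance $\bP^2$ with an irreducible cubic. The second is hyperK\"ahler rotation. Collins--Jacob--Lin constructed special Lagrangian fibrations when $D$ is smooth and $Y$ is a del Pezzo or rational elliptic surface \cite{CJL1}, and when $D$ is an $I_k$ fibre of a rational elliptic surface \cite{CJL2}. They replace $\omega$ by a complete Ricci-flat form on $X$, which does not extend to $Y$. Lau--Lee--Lin \cite{LLL} then used the rotation to determine the complex affine structure for $\bP^2$, by computing with elliptic curves in place of the inexplicit special Lagrangian tori.

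As far as we know, Conjecture \ref{conj} had not been proved for any smooth K\"ahler form on a pair without circle symmetry. For a general pair with $D$ singular, we know of no earlier special Lagrangian fibration for any K\"ahler form on $X$. Almost toric fibrations \cite{Sy} serve as a substitute, but their fibres need not be special. Some control of $\omega$ at infinity is necessary: Yuan \cite{Yu} recently found an exact K\"ahler form on $(\C^\ast)^2$ with no special Lagrangian fibration by compact fibres. We show that it is enough for $\omega$ to be K\"ahler on $Y$.

\begin{thm}[={\bf Theorem} \ref{main}]
Conjecture \ref{conj} holds for every such pair $(Y,D)$ and every K\"ahler form on $Y$. The fibration has finitely many singular fibres, all of Kodaira type.
\end{thm}

No positivity of $D$ is assumed, and the pair need not be close to a degeneration. For example, the complement of a smooth cubic in $\bP^2$, with the Fubini--Study form, has a special Lagrangian fibration with exactly three nodal fibres (Corollary \ref{plane}).

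Our starting point is the rotation trick as it is used in \cite[\S3.2]{LLL}. Without the Ricci-flat condition the rotation can still be performed at each point. It gives an almost complex structure compatible with $\re\Omega$, whose curves are the special Lagrangians. This observation is not new; compare Donaldson \cite{Do} and the nonlinear Cauchy--Riemann equation of Joyce \cite{J1}. The plan of constructing tori near infinity and moving them inwards is that of \cite{CJL1}.

Two points need new arguments. First, the end of $X$ is incomplete and the tori there are thin, with degenerating conformal structure. We construct one through every point near $D$, including near nodes at which the branches are not orthogonal. These tori then prevent all other curves from escaping. Thin tori in degenerating hypersurfaces were studied earlier by Ruan \cite{R}. Second, the rotated structure is neither integrable nor generic, so we prove the finiteness of the singular fibres by a topological argument.

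The same arguments have the following consequences.

\begin{thm}[={\bf Theorems} \ref{k3}, \ref{fano}, \ref{conic}]\label{further}\
\begin{enumerate}
\item If a Ricci-flat K3 surface admits a special Lagrangian fibration, then it admits one for every K\"ahler form in the same class.
\item Let $D$ be a smooth anti-canonical surface in a Fano threefold $Y$, and let $\omega\in c_1(Y)$ be K\"ahler. For a suitable phase, $D$ has a special Lagrangian fibration, and $Y\setminus D$ is fibred by special Lagrangian tori near each of its smooth fibres.
\item The threefolds $uv=f(z_1,z_2)$ of \S\ref{sec:conic}, with any circle-invariant K\"ahler form on their compactification, are fibred by special Lagrangian tori outside one level set of the moment map.
\end{enumerate}
\end{thm}

\subsection*{Outline of the paper}
In Section \ref{sec:review} we recall the deformation theory of special Lagrangians and describe the fibre class. In Section \ref{sec:proof} we explain the rotation, construct the tori near $D$ and prove the main theorem. Section \ref{sec:further} proves Theorem \ref{further}. The estimates for thin tori are deferred to Appendix \ref{app}.

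\section{Special Lagrangians in Log Calabi--Yau Surfaces}\label{sec:review}

Let $X$ be a complex manifold with a K\"ahler form $\omega$ and a holomorphic volume form $\Omega$. We impose no relation between them.

\begin{definition}
A half-dimensional submanifold $L$ is special Lagrangian if $\omega|_L=0$ and $\im\Omega|_L=0$. It is oriented by $\re\Omega$. When $\dim_\C X=2$, a special Lagrangian fibration is a proper continuous map from $X$ onto a real surface, which is a smooth bundle of special Lagrangian tori outside finitely many fibres. Each remaining fibre is required to be a finite union of branched immersed special Lagrangian surfaces.
\end{definition}

We use McLean's theorem in its form with parameters.

\begin{thm}[\cite{McL}, {\cite[\S8.4]{J2}}]\label{mclean}
Let $(\omega_t,\Omega_t)$ be a smooth family of such structures, and let $L$ be a compact embedded special Lagrangian for $t=0$. Assume that $\omega_t|_L$ and $\im\Omega_t|_L$ are exact. Then for small $t$ the special Lagrangians near $L$ form a manifold of dimension $b_1(L)$, and they vary smoothly with $t$. The tangent space at $L$ consists of the normal fields $v$ for which $\iota_v\omega_0|_L$ and $\iota_v\im\Omega_0|_L$ are closed.
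\end{thm}

Now let $Y$ be a smooth projective rational surface, and let $D\in|-K_Y|$ be reduced with at worst nodes. Then $D$ is connected, and it is either an elliptic curve or a cycle of rational curves, possibly irreducible. Put $X=Y\setminus D$ and let $\Omega$ be a holomorphic volume form on $X$ with simple poles along $D$. We normalize the residue $\rho$ on the smooth locus $D_{\rm reg}$ by
\begin{equation}\label{residue}
\Omega=\rho\wedge\frac{d\sigma}{i\sigma}+(\text{holomorphic}),
\end{equation}
where $\sigma$ is a local equation of $D$. The \emph{tube} over a loop $\gamma\subset D_{\rm reg}$ is the boundary of a small normal disc bundle over $\gamma$. Its $\Omega$-period is $2\pi\int_\gamma\rho$.

If $D$ is smooth, choose any simple closed geodesic $\gamma$ of the flat metric $|\rho|^2$. If $D$ is singular, each component of $D_{\rm reg}$ is a copy of $\C^\ast$ on which $\rho$ is a nonzero multiple of $dz/z$, and we let $\gamma$ be a circle $|z|=\text{const}$. Near a node $w_1w_2=0$, the torus $|w_1|=|w_2|=\eps$ is a tube for both branches. Hence the class of the tube does not depend on the component, up to sign.

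In both cases let $F\in\HH_2(X,\Z)$ be the class of the tube over $\gamma$, and fix the phase of $\Omega$ by
\begin{equation}\label{phase}
\int_F\Omega\in\R_+ .
\end{equation}
The equation $\im\rho=0$ then foliates $D_{\rm reg}$ by circles, which we call the \emph{special circles}. When they are oriented by $\re\rho$, all their tubes have class $F$.

\begin{lem}\label{class}
The class $F$ is primitive, it maps to zero in $\HH_2(Y,\Z)$, and $F\cdot A=0$ for every $A\in\HH_2(X,\Z)$.
\end{lem}
\begin{proof}
The tube bounds a solid torus in $Y$, and it can be pushed out of any compact subset of $X$. This gives the last two claims. Since $\HH_3(Y,\Z)=0$, we have an exact sequence
\[
0\to\HH_3(Y,X;\Z)\to\HH_2(X,\Z)\to\HH_2(Y,\Z),
\]
whose last term is torsion free. Some loop in $D$ meets $\gamma$ once, and so has intersection number $\pm1$ with the solid torus. Thus the solid torus is primitive in $\HH_3(Y,X;\Z)$, and $F$ is primitive.
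\end{proof}

\section{Construction of the Fibration}\label{sec:proof}

\subsection{A rotation trick without Ricci-flatness}
In this subsection $(X,\omega,\Omega)$ is any K\"ahler surface with a holomorphic volume form. Write $\Omega=\alpha+i\beta$.

\begin{lem}\label{rotation}
There is a smooth almost complex structure $J$ on $X$, depending smoothly on $\omega$, with the following properties.
\begin{enumerate}
\item $J$ is compatible with the symplectic form $\alpha$, and $c_1(TX,J)=0$.
\item A tangent $2$-plane is $J$-complex if and only if $\omega$ and $\beta$ vanish on it.
\item There is a smooth function $\psi>0$ with $\beta(v,e)=\pm\psi\,\omega(v,Je)$ for all $v,e$, the sign being constant.
\end{enumerate}
\end{lem}
\begin{proof}
Let $g$ be the K\"ahler metric. On each tangent space there are unitary coordinates in which $\Omega=\psi\,dz_1\wedge dz_2$ with $\psi>0$. Then $(\alpha,\beta,\psi\omega)$ is $\psi$ times the standard hyperK\"ahler triple of $\C^2$. Define $J$ by $\alpha=\psi\,g(J\cdot,\cdot)$. For one choice of sign, $\psi\omega\pm i\beta$ is a nowhere vanishing form of $J$-type $(2,0)$. This gives (2), (3) and the vanishing of $c_1$. Finally $\alpha$ is closed because $\Omega$ is holomorphic.
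\end{proof}

If $\omega$ is Ricci-flat with $\psi$ constant, this is the rotation used in \cite{CJL1,LLL}. In general $J$ is not integrable.

By a \emph{$J$-curve} we mean a finite union of images of nonconstant $J$-holomorphic maps from closed Riemann surfaces. We use three standard facts, valid for any smooth $J$ in real dimension four \cite{McD,MW}. Distinct irreducible $J$-curves meet in finitely many points, each with positive multiplicity. Near each point, a $J$-curve is topologically equivalent to a complex plane curve. An irreducible $J$-curve $\Sigma$ of geometric genus $g$ satisfies the adjunction formula, which here reads
\begin{equation}\label{adj}
\Sigma^2=2g-2+2\delta ,
\end{equation}
where $\delta\ge0$ is the sum of the $\delta$-invariants of the singularities. We also use Gromov's compactness theorem \cite{Gv} for curves of bounded genus and $\alpha$-area in a compact set.

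\begin{lem}\label{local}
Let $L\subset X$ be an embedded special Lagrangian torus. Its special Lagrangian deformations are the fibres of a smooth fibration of a neighborhood of $L$ over a disc.
\end{lem}
\begin{proof}
By Theorem \ref{mclean} the deformations form a smooth $2$-dimensional family. Let $v\neq0$ be an infinitesimal deformation and put $\eta=\iota_v\omega|_L$. By Lemma \ref{rotation}(3),
\[
d\eta=0,\qquad d(\psi\ast\eta)=0 .
\]
Locally $\eta=du$ with $\operatorname{div}(\psi\nabla u)=0$. By \cite{HW}, the zeros of $\eta$ are isolated and have negative index. As $\chi(L)=0$, there are none. Hence the evaluation map from the total space of the family to $X$ is a local diffeomorphism along $L$. It is injective on $L$, so it is an open embedding once the family is shrunk.
\end{proof}

\subsection{Special Lagrangian tori near $D$}\

\medskip
\paragraph{\bf (A) Smooth points}
The following statement is local along $D$ and holds in every dimension.

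\begin{prop}\label{thin}
Let $(Y,\omega)$ be a K\"ahler manifold of dimension $n\ge2$, not necessarily compact. Let $\Omega$ be a meromorphic $n$-form without zeros, with a simple pole along a smooth hypersurface $D$ and residue $\rho$ as in \eqref{residue}. Let $\Lambda$ be a fibre of a smooth fibration of an open subset of $D$ by special Lagrangian tori for $(\omega|_D,\rho)$. Assume that the normal bundle of $D$ is topologically trivial on $\Lambda$.

Then $\Lambda$ has a neighborhood $V\subset Y$ such that every $m\in V\setminus D$ lies on an embedded special Lagrangian torus $T_m\subset Y\setminus D$, isotopic to the tube over $\Lambda$. These tori are the fibres of a smooth fibration of an open set. As $m$ tends to $p\in V\cap D$, the torus $T_m$ converges in the Hausdorff sense to the fibre through $p$.

If $\omega$, $\Omega$ and the fibration of $D$ depend smoothly on a small parameter, then $V$ can be chosen independently of the parameter, with all the $T_m$ in any prescribed neighborhood of $\Lambda$.
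\end{prop}

The proof is given in Appendix \ref{app}.

\medskip
\paragraph{\bf (B) Nodes}
We return to the pair $(Y,D)$ of Section \ref{sec:review}, and fix a K\"ahler form $\omega$ on $Y$.

\begin{prop}\label{collar}
Let $m_k\in X$ converge to $p\in D$. For large $k$ there is an embedded special Lagrangian torus $T_k\subset X$ of class $F$ through $m_k$. It converges to the special circle through $p$ if $p\in D_{\rm reg}$, and to $p$ if $p$ is a node.
\end{prop}
\begin{proof}
For $p\in D_{\rm reg}$ this is Proposition \ref{thin}. Let $p$ be a node. Since $F^2=0$, positivity of intersections shows that at most one such torus passes through a given point. So it is enough to show that every subsequence has a further subsequence for which the claim holds.

Choose holomorphic coordinates $w=(w_1,w_2)$ centered at $p$ with $D=\{w_1w_2=0\}$, and write
\[
\Omega=b(w)\,\frac{dw_1}{w_1}\wedge\frac{dw_2}{w_2}.
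\]
By \eqref{phase}, $b(0)$ is real and nonzero. Let $S_R(w)=Rw$ and set
\[
\omega_R=R^{-2}S_R^\ast\omega,\qquad \Omega_R=S_R^\ast\Omega .
\]
On bounded sets these extend smoothly across $R=0$. The limit $\omega_0$ is the constant K\"ahler form of a Hermitian norm $\|\cdot\|$, and $\Omega_0=b(0)\,d\log w_1\wedge d\log w_2$. Write $m_k=R_km_k'$ with $\|m_k'\|=1$ and $R_k\to0^+$. We may assume that $m_k'\to m'$. It suffices to find a special Lagrangian torus for $(\omega_{R_k},\Omega_{R_k})$ through $m_k'$, which lies in $\{\|w\|<2\}$ and is isotopic in $(\C^\ast)^2$ to a product of circles.

Suppose that $m'\notin D$. The axes need not be orthogonal, but the diagonal circle action preserves $\omega_0$ and $\Omega_0$. Its generator $\xi$ satisfies
\[
\iota_\xi\omega_0=-\tfrac12\,d\|w\|^2,\qquad
\iota_\xi\im\Omega_0=b(0)\,d\log|w_2/w_1| .
\]
The common level sets of $\|w\|$ and $|w_2/w_1|$ are tori tangent to $\xi$, so they are special Lagrangian for $R=0$. Let $L$ be the one through $m'$. The periods of $\omega_R$ and $\im\Omega_R$ on $L$ vanish. By Theorem \ref{mclean} and Lemma \ref{local}, the deformations of $L$ for $(\omega_R,\Omega_R)$ have an evaluation map which depends smoothly on $R$ and is an open embedding at $R=0$. Hence they cover a fixed neighborhood of $m'$ for all small $R$.

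Suppose that $m'\in D$. Then $m'$ is a smooth point of $D$. The special circles for $\Omega_R$ near $m'$ depend smoothly on $R$, and for $R=0$ they are the circles $\|w\|=\text{const}$ in that axis. The last part of Proposition \ref{thin} now gives the torus.
\end{proof}

\subsection{Curves in the fibre class}\label{sec:curves}
We work in a setting which also covers K3 surfaces. Let $(X,\omega,\Omega)$ be a connected K\"ahler surface with a holomorphic volume form, and let $F\in\HH_2(X,\Z)$. An \emph{$F$-curve} is a connected $J$-curve $\Sigma$ whose irreducible components satisfy $\sum n_i[\Sigma_i]=F$ for some positive integers $n_i$. It is \emph{regular} if it is an embedded torus, and \emph{singular} otherwise. We assume:
\begin{enumerate}
\item[(H1)] $F$ is primitive, $F^2=0$, and $F\cdot\Sigma\ge0$ for every irreducible $J$-curve $\Sigma$.
\item[(H2)] The $F$-curves which meet a given compact subset of $X$ all lie in one compact subset of $X$.
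\end{enumerate}

\medskip
\paragraph{\bf (A) Classification}

\begin{lem}\label{kodaira}
Two $F$-curves are equal or disjoint. Every $F$-curve $\Sigma$ has the configuration of a non-multiple Kodaira fibre, and it has a neighborhood $W$ such that $W\setminus\Sigma$ is homotopy equivalent to a torus bundle over the circle.
\end{lem}
\begin{proof}
Since $\sum n_iF\cdot\Sigma_i=0$, (H1) gives $F\cdot\Sigma_i=0$ for all $i$. Let $\Sigma'$ be another $F$-curve and let $\Sigma'_j$ be a component not contained in $\Sigma$. Then $\sum_in_i\,\Sigma_i\cdot\Sigma_j'=F\cdot\Sigma'_j=0$, so $\Sigma_j'$ misses $\Sigma$. As $\Sigma'$ is connected, it is contained in $\Sigma$ or disjoint from it. The first claim follows by symmetry.

If $\Sigma$ is irreducible, then $[\Sigma]=F$ because $F$ is primitive. By \eqref{adj} we have $g+\delta=1$. So $\Sigma$ is an embedded torus, or a sphere with one node or one ordinary cusp. If $\Sigma$ is reducible, connectedness gives
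\[
n_i\Sigma_i^2=-\sum_{j\ne i}n_j\,\Sigma_i\cdot\Sigma_j<0 .
\]
By \eqref{adj}, each $\Sigma_i$ is an embedded sphere of square $-2$. Thus $(-\Sigma_i\cdot\Sigma_j)$ is an indecomposable symmetric generalized Cartan matrix with the primitive positive null vector $(n_i)$. It is therefore of affine type $A$, $D$ or $E$, and we obtain Kodaira's list \cite[V.7]{BHPV}.

A regular neighborhood $W$ of $\Sigma$ is made of balls around the singular points, in which $\Sigma$ is the cone over an algebraic link, and of disc bundles over the rest of $\Sigma$. The pair $(W,\Sigma)$ is determined up to homeomorphism by these links, the incidence relations, and the genera and self-intersections of the components. Hence it is homeomorphic to a neighborhood of the corresponding fibre of an elliptic surface. This proves the last claim.
\end{proof}

\medskip
\paragraph{\bf (B) Finiteness}

\begin{lem}\label{finite}
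Only finitely many singular $F$-curves meet a given compact set.
\end{lem}
\begin{proof}
Suppose that $\Sigma^{(k)}$ is a sequence of distinct such curves. By (H2) they lie in one compact set. Their components are spheres, and the total area, with multiplicities, is $\int_F\alpha$. The area of a nonconstant $J$-holomorphic sphere in a fixed compact set has a positive lower bound. So the number of components and their multiplicities are bounded. By Gromov's theorem, a subsequence converges in the Hausdorff sense to an $F$-curve $\Sigma$.

Let $W$ be the neighborhood of $\Sigma$ from Lemma \ref{kodaira}. At most one $\Sigma^{(k)}$ meets $\Sigma$, so $\Sigma^{(k)}\subset W\setminus\Sigma$ for large $k$. But $\pi_2(W\setminus\Sigma)=0$. Each component of $\Sigma^{(k)}$ is then a null-homotopic sphere of positive $\alpha$-area, which is impossible.
\end{proof}

\medskip
\paragraph{\bf (C) The fibration}

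\begin{prop}\label{fill}
Assume in addition that $X=Y\setminus D$, where $Y$ is a compact simply connected complex surface and $D$ is empty or a connected curve. Suppose that there is a regular $F$-curve, and that there are only finitely many singular ones. Then there is a continuous surjection $\bar\pi\colon Y\to S^2$ whose fibres are the $F$-curves, together with $D$ if $D\neq\emptyset$. Its restriction to $X$ is a special Lagrangian fibration.
\end{prop}
\begin{proof}
Let $U$ be the union of the regular $F$-curves and $Z$ the union of the singular ones. By Lemma \ref{local}, $U$ is open. Let $p\in X$ be a limit of points of $U$. By (H2) and Gromov's theorem, the tori through these points subconverge to an $F$-curve through $p$. Thus $U$ is closed in $X\setminus Z$. The latter is connected, since $Z$ has real codimension two. Hence $U=X\setminus Z$.

By Lemmas \ref{local} and \ref{kodaira}, the regular $F$-curves are the fibres of a smooth torus bundle $U\to B_0$ over a connected surface. Now $U$ is the interior of a compact manifold with boundary. It has one end for each singular $F$-curve, and one for $D$ if $D\ne\emptyset$. The map $U\to B_0$ is proper with connected fibres, so it is bijective on ends and surjective on fundamental groups. Thus $\pi_1(B_0)$ is finitely generated, and $B_0$ is a closed surface $\bar B$ with one point removed for each end. Sending each singular $F$-curve, and $D$, to the corresponding point gives a continuous map $\bar\pi\colon Y\to\bar B$.

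Since $Y$ is simply connected, $\bar\pi$ lifts to the universal cover of $\bar B$. The lift is constant on the fibres of $\bar\pi$, which are connected. It therefore descends to a section of the universal cover, and $\bar B=S^2$.
\end{proof}

\subsection{Proof of the Main Theorem}

\begin{thm}\label{main}
Let $Y$ be a smooth projective rational surface, let $D\in|-K_Y|$ be reduced with at worst nodes, and let $\omega$ be any K\"ahler form on $Y$. Choose $F$ and $\Omega$ as in Section \ref{sec:review}. Then $X=Y\setminus D$ admits a special Lagrangian fibration $\pi\colon X\to\R^2$ with fibre class $F$. Moreover:
\begin{enumerate}
\item The singular fibres are non-multiple Kodaira configurations, and their Euler characteristics add up to $\chi(X)$.
\item As $m\in X$ tends to $p\in D_{\rm reg}$, the fibre through $m$ is isotopic to the tube over the special circle through $p$, and converges to that circle. As $m$ tends to a node, the fibre converges to the node.
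\item Every compact connected immersed special Lagrangian of $(X,\omega,\Omega)$ is contained in a fibre. In particular the fibration is unique.
\end{enumerate}
\end{thm}
\begin{proof}
Condition (H1) follows from Lemma \ref{class}. Hence two $F$-curves are equal or disjoint, because the proof of Lemma \ref{kodaira} uses only (H1).

Let $\Sigma^{(k)}$ be $F$-curves containing points $m_k$ which converge to a point of $D$. For large $k$, the curve $\Sigma^{(k)}$ meets the torus $T_k$ of Proposition \ref{collar}, and so equals it. Thus $\Sigma^{(k)}$ is regular and eventually misses any given compact subset of $X$. This proves (H2). It also shows that the singular $F$-curves stay in a compact set, so there are finitely many by Lemma \ref{finite}. Proposition \ref{fill} now gives $\pi$.

Statement (1) follows from Lemma \ref{kodaira} and the additivity of the Euler characteristic. Statement (2) is Propositions \ref{thin} and \ref{collar}. For (3), such a special Lagrangian is an irreducible $J$-curve. It meets some fibre and has intersection number zero with $F$, so it is a component of that fibre.
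\end{proof}

\begin{rmk}
The fibres are smooth away from finitely many points, but along the singular fibres we claim only that the map $\pi$ is continuous. When $D$ is smooth, the theorem gives one fibration for each primitive class in $\HH_1(D,\Z)$ up to sign.
\end{rmk}

Auroux \cite[Conjecture 2.9]{A2} predicted three nodal fibres for a smooth cubic in the generic case. No genericity is needed.

\begin{cor}\label{plane}
Let $D\subset\bP^2$ be a smooth cubic and $\omega$ any K\"ahler form on $\bP^2$. Then $\pi$ has exactly three singular fibres, each a sphere with one node. For an irreducible nodal cubic there are exactly two, again nodal.
\end{cor}
\begin{proof}
The map $\HH_2(X,\Z)\to\HH_2(\bP^2,\Z)$ is zero. So $X$ contains no sphere of square $-2$, and all fibres are irreducible. A fibre near $D$ contains a meridian of $D$, which generates $\HH_1(X,\Z)=\Z/3$. All smooth fibres are isotopic, so none lies in a simply connected open subset of $X$. A cuspidal fibre has a simply connected neighborhood, and is therefore excluded. Each singular fibre is thus nodal, with Euler characteristic one. Finally $\chi(X)=3-\chi(D)$.
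\end{proof}

\section{Fibrations on K3 surfaces and threefolds}\label{sec:further}

\subsection{K3 surfaces}
Let $X$ be a K3 surface with a Ricci-flat K\"ahler form $\omega_0$. If $[\omega_0]$ is orthogonal to a nonzero integral isotropic class, then hyperK\"ahler rotation gives a special Lagrangian fibration for a suitable phase of $\Omega$ \cite[\S1]{GW}. Fibrations for particular non-Ricci-flat forms on compact Calabi--Yau manifolds were constructed by Goldstein \cite{Go2}.

\begin{thm}\label{k3}
If $(X,\omega_0,\Omega)$ admits a special Lagrangian fibration with fibre class $F$, then so does $(X,\omega,\Omega)$ for every K\"ahler form $\omega\in[\omega_0]$.
\end{thm}
\begin{proof}
Let $\omega_t=(1-t)\omega_0+t\omega$, and let $J_t$ be given by Lemma \ref{rotation}. Then $(X,J_0)$ is a K3 surface with K\"ahler form $\alpha$. The class $F$ is that of a smooth elliptic curve on it, so it is primitive and nef, with $F^2=0$.

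We check (H1) for $J_t$. The orthogonal complement of $[\omega]$ and $[\beta]$ has signature $(1,19)$. It contains $[\alpha]$, $F$ and the class of any irreducible $J_t$-curve $\Sigma$, and the last two pair positively with $[\alpha]$. If $\Sigma^2\ge0$, then $F$ and $[\Sigma]$ lie in the same closed positive cone, so $F\cdot\Sigma\ge0$. Otherwise $\Sigma^2=-2$ by \eqref{adj}. Then $[\Sigma]$ is effective on $(X,J_0)$ by Riemann--Roch, and again $F\cdot\Sigma\ge0$. Condition (H2) holds because $X$ is compact.

Let $I$ be the set of $t\in[0,1]$ for which $J_t$ has a regular $F$-curve. For $t\in I$, Lemma \ref{finite} and Proposition \ref{fill} give a fibration. The set $I$ contains $0$, and it is open by Theorem \ref{mclean}. Let $t_k\in I$ converge to $t$, and let $p\in X$. There are smooth fibres for $t_k$ through points converging to $p$. By Gromov's theorem they subconverge to an $F$-curve for $J_t$ through $p$. So these $F$-curves cover $X$. Only finitely many are singular by Lemma \ref{finite}, and hence $t\in I$. Thus $I=[0,1]$.
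\end{proof}

\subsection{Fano threefolds}
The restriction of a K\"ahler form to an anti-canonical K3 surface is in general not Ricci-flat. Theorem \ref{k3} therefore supplies the boundary data for \cite[Conjecture 7.3]{A1} in dimension three.

\begin{thm}\label{fano}
Let $Y$ be a smooth Fano threefold, $D\in|-K_Y|$ a smooth surface and $\omega\in c_1(Y)$ a K\"ahler form. For a suitable phase of $\Omega$, the surface $(D,\omega|_D,\rho)$ admits a special Lagrangian fibration. Each smooth fibre $\Lambda$ has a neighborhood $V\subset Y$ such that $V\setminus D$ lies in an open set smoothly fibred by special Lagrangian $3$-tori. These tori collapse to the fibres of $D$ as they approach $D$.
\end{thm}
\begin{proof}
The lattice $[\omega|_D]^\perp\subset\HH^2(D,\Z)$ is indefinite of rank $21$, so it contains a nonzero isotropic class. Theorem \ref{k3} gives the fibration of $D$. The normal bundle of $D$ has first Chern class $[\omega|_D]$, so it is trivial on $\Lambda$. Now apply Proposition \ref{thin}.
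\end{proof}

\subsection{Conic bundles}\label{sec:conic}
Let $Y$ be a smooth projective toric surface with toric boundary $D$, so that $X=(\C^\ast)^2$. Let $C\subset Y$ be a smooth connected curve transverse to the strata of $D$, defined on $X$ by a Laurent polynomial $f$. Let $\hat Y$ be the blow-up of $Y\times\bP^1$ along $C\times\{0\}$, and let $u$ be the coordinate on $\bP^1$. Removing the preimage of $D$ and the proper transforms of $Y\times\{0,\infty\}$ leaves
\[
\hat X=\{uv=f(z_1,z_2)\}\subset\C^2\times(\C^\ast)^2,\qquad
\hat\Omega=\Omega\wedge\frac{du}{iu}.
\]
Threefolds of this form occur as mirrors of toric Calabi--Yau threefolds. Abouzaid--Auroux--Katzarkov \cite{AAK} constructed Lagrangian fibrations on them by symplectic reduction, without the special condition.

The rotation of $u$ lifts to a circle action on $\hat Y$. Its fixed locus consists of two copies of $Y$ and one of $C$, and it is free elsewhere. Let $\hat\omega$ be any invariant K\"ahler form on $\hat Y$, with moment map $\mu$, and let $a_0$ be the value of $\mu$ on the copy of $C$.

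\begin{thm}\label{conic}
The open dense set $\hat X\setminus\mu^{-1}(a_0)$ is smoothly fibred by special Lagrangian $3$-tori for $(\hat\omega,\hat\Omega)$.
\end{thm}
\begin{proof}
Let $a\ne a_0$ lie in the interior of $\mu(\hat Y)$. Each fibre of $\hat Y\to Y$ is a rational curve or a chain of two, and it meets $\mu^{-1}(a)$ in one orbit. Hence the K\"ahler quotient at $a$ is $Y$, with a K\"ahler form $\omega_a$ depending smoothly on $a$. Theorem \ref{main} gives a special Lagrangian fibration of $(X,\omega_a,\Omega)$. It has no singular fibres, since $\chi(X)=0$ and singular Kodaira fibres have positive Euler characteristic. It depends smoothly on $a$ by Theorem \ref{mclean}, Lemma \ref{local} and uniqueness.

Let $\hat T\subset\mu^{-1}(a)$ be the preimage of a fibre $T$. It is a trivial circle bundle over $T$, because $T$ is null-homologous in $Y$. The restriction of $\hat\omega$ to $\hat T$ is the pullback of $\omega_a|_T=0$. The contraction of $\hat\Omega$ with the generator of the action is the pullback of $\Omega$, so $\im\hat\Omega|_{\hat T}=0$.
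\end{proof}

\begin{rmk}
We do not prove that this fibration extends over $\mu^{-1}(a_0)$. The reduced form there is singular along $C$, and the singular fibres described by Joyce \cite{J1} are expected to appear.
\end{rmk}

\appendix
\section{The proof of Proposition \ref{thin}}\label{app}

\paragraph{\bf (A) Coordinates}
Choose action-angle coordinates $(x,y)\in(\R/\Z)^{n-1}\times\R^{n-1}$ on $D$ near $\Lambda=\{y=0\}$. Thus $\omega|_D=\sum dx_j\wedge dy_j$, and the fibres are the tori $y=\text{const}$. We orient them by $\re\rho$. Then
\[
\rho=\rho_0\bigwedge_{j}\Big(dx_j+\sum_k\kappa_{jk}\,dy_k\Big).
\]
Here $\kappa(x,y)$ is symmetric with positive definite imaginary part, because the complex structure is compatible with $\omega$. Also $\rho_0(x,y)>0$, because the fibres are special.

The $\omega$-orthogonal complement of $TD$ is a complex line bundle, which has a unit section near $\Lambda$. The symplectic neighborhood theorem gives smooth coordinates $(x,y,w)$ on $Y$, with $w=re^{i\theta}$, such that
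\[
D=\{w=0\},\qquad \omega=\sum dx_j\wedge dy_j+r\,dr\wedge d\theta,
\]
and such that $dw$ and the differential of the projection to $D$ are complex linear at the points of $D$. If $\sigma$ is a local holomorphic equation of $D$, then along $D$ we have $d\sigma=c\,dw$ with $c\neq0$, and $\sigma\Omega=-ic\,\rho\wedge dw$. By Taylor's formula, $\sigma/w$ is a smooth function of $(x,y,r,\theta)$ up to $r=0$, where it equals $c$. Therefore
\begin{equation}\label{expansion}
r\,\Omega=\rho\wedge(r\,d\theta-i\,dr)+rE,
\end{equation}
where the coefficients of $E$ in the coframe $dx,dy,dr,r\,d\theta$ are smooth in $(x,y,r,\theta)$ up to $r=0$.

\medskip
\paragraph{\bf (B) The equation}
Let $m$ have coordinates $(x_0,y_0,\eps,\theta_0)$, with $y_0$ in a fixed small ball and $\eps>0$ small. Below, $C$ denotes constants independent of $m$. Consider the flat torus
\[
\mathbb T_\eps=(\R/\Z)^{n-1}\times\R/2\pi\eps\Z
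\]
with coordinates $(x,\tau)$ and base point $o=(x_0,\eps\theta_0)$. For a function $G$ on $\mathbb T_\eps$, taken modulo constants, put
\[
P=G_x-G_x(o),\qquad Q=\eps^{-1}\big(G_\tau-G_\tau(o)\big),\qquad s=\sqrt{1-2Q}.
\]
When $P$ and $Q$ are small, the equations
\begin{equation}\label{graph}
\theta=\tau/\eps,\qquad y=y_0+P,\qquad r=\eps s
\end{equation}
define an embedded torus $T_G$ through $m$, isotopic to the tube over $\Lambda$. On it,
\[
dy=dG_x,\qquad r\,d\theta=s\,d\tau,\qquad dr=-s^{-1}dG_\tau .
\]
Hence $\omega|_{T_G}=\sum dx_j\wedge dG_{x_j}+d\tau\wedge dG_\tau=0$. Substituting in \eqref{expansion} gives
\begin{equation}\label{det}
r\,\Omega|_{T_G}=\rho_0s\,\Big(\det\big(I+K\nabla^2G\big)+\eps E_1\Big)\,dx\wedge d\tau,
\qquad
K=\begin{bmatrix}\kappa(x,y_0+P)&0\\0&is^{-2}\end{bmatrix}.
\end{equation}
Here $E_1$ is a smooth function of $x,y_0,\theta,\eps$ and $\Xi=(P,Q,\nabla^2G)$, up to $\eps=0$.

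Let $\Phi(G)$ be the argument of the factor in large parentheses. The determinant equals $1$ whenever $\nabla^2G=0$, so it has no linear terms in $P$ or $Q$. Thus $\Phi(G)=\mathcal LG+\mathcal N(G)$, where
\begin{align*}
\mathcal LG&=\sum_{j,k}\im\kappa_{jk}(x,y_0)\,G_{x_jx_k}+G_{\tau\tau},\\
\mathcal N(G)&=N_0(x,y_0,\Xi)+\eps N_1(x,y_0,\tau/\eps,\eps,\Xi).
\end{align*}
The functions $N_0,N_1$ are smooth, and $N_0$ vanishes to second order at $\Xi=0$.

\medskip
\paragraph{\bf (C) Estimates}
Let $|\cdot|_{1/2}$ be the $C^{0,1/2}$ norm of the lift of a function to $\R^n$, and put $\|G\|=|\nabla^2G|_{1/2}$.

\begin{lem}\label{nonlinear}
We have $|\Xi|_{1/2}\le C\|G\|$. For small $\delta$ and $\|G\|,\|G'\|\le\delta$,
\[
|\mathcal N(0)|_{1/2}\le C\eps^{1/2},\qquad
|\mathcal N(G)-\mathcal N(G')|_{1/2}\le C(\delta+\eps^{1/2})\|G-G'\|.
\]
\end{lem}
\begin{proof}
The bound on $P$ holds because $\mathbb T_\eps$ has bounded diameter. Since $G_\tau$ has mean zero on each $\tau$-circle, integration by parts gives
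\begin{equation}\label{average}
\eps^{-1}G_\tau(x,\tau)=\frac1{2\pi}\int_0^{2\pi}\vartheta\,G_{\tau\tau}(x,\tau+\eps\vartheta)\,d\vartheta .
\end{equation}
The norm $|\cdot|_{1/2}$ is translation invariant, so $|Q|_{1/2}\le C\|G\|$.

Next, $|e^{i\tau/\eps}|_{1/2}\le C\eps^{-1/2}$. For $\|G\|\le\delta$, the composite functions therefore satisfy
\[
|\partial_\Xi N_0|_{1/2}\le C\delta,\qquad
|N_1|_{1/2}+|\partial_\Xi N_1|_{1/2}\le C\eps^{-1/2}.
\]
This bounds $\mathcal N(0)$. As $\Xi$ is linear in $G$, integration along the segment from $G'$ to $G$ gives the last estimate.
\end{proof}

\begin{lem}\label{linear}
For small $\eps$ and every $h\in C^{0,1/2}(\mathbb T_\eps)$, there are a unique $c\in\R$ and a unique $G$ modulo constants with $\mathcal LG=h+c$. They satisfy $|c|+\|G\|\le C|h|_{1/2}$.
\end{lem}
\begin{proof}
The operator $\mathcal L$ is elliptic of index zero. By the maximum principle, its kernel consists of the constants and its image contains no nonzero constant. This gives existence and uniqueness. Evaluating at the extrema of $G$ gives $|c|\le\sup|h|$.

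The interior Schauder estimate on unit balls in $\R^n$ gives
\[
\|G\|\le C\big(|h|_{1/2}+\operatorname{osc}G\big).
\]
Let $\bar G(x)$ and $\bar h(x)$ be the averages over $\tau$. The coefficients of $\mathcal L$ do not depend on $\tau$, so $\mathcal L\bar G=\bar h+c$ on the fixed torus $(\R/\Z)^{n-1}$. Hence $\operatorname{osc}\bar G\le C|h|_{1/2}$. By \eqref{average}, $|G-\bar G|\le C\eps^2\|G\|$. For small $\eps$ this term is absorbed on the left.
\end{proof}

\medskip
\paragraph{\bf (D) Conclusion}
Consider the map sending $G$ to the solution $\tilde G$ of $\mathcal L\tilde G=-\mathcal N(G)+c$. By Lemmas \ref{nonlinear} and \ref{linear}, it is a contraction of the ball $\|G\|\le\delta$, for a fixed small $\delta$ and all small $\eps$. So this ball contains a unique $G$ for which $\Phi(G)$ is a constant $c$, and
\begin{equation}\label{size}
|c|+\|G\|\le C\eps^{1/2}.
\end{equation}
This $G$ is smooth by elliptic regularity. By \eqref{det}, the period of $\Omega$ on $T_G$ has argument $c$. But this period is $2\pi\int_\Lambda\rho>0$, so $c=0$. Thus $T_m:=T_G$ is special Lagrangian. By \eqref{size}, on $T_m$ we have $y=y_0+O(\eps^{1/2})$ and $r=\eps(1+O(\eps^{1/2}))$. This proves the convergence as $m$ tends to $D$.

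It remains to see that the $T_m$ form a fibration. Regard $G$ as a function of $(x,\theta)$. Then \eqref{graph} says that $y-G_x$ and $\frac12r^2+G_\theta$ are constant, a description which does not involve the base point. So if $m'\in T_m$, the same $G$ describes $T_m$ in the construction based at $m'$. Its norm changes by a bounded factor, and remains below $\delta$ by \eqref{size}. Uniqueness gives $T_{m'}=T_m$.

By the implicit function theorem, $G$ depends smoothly on $m$. Define $\pi(m)$ to be the value of $(y,r)$ at the point of $T_m$ where $(x,\theta)=(0,0)$. This map is smooth, and its fibres are the tori $T_m$. For fixed $(x,\theta)$, the map $(y,r)\mapsto\pi$ has a smooth inverse, obtained by exchanging the roles of $(x,\theta)$ and $(0,0)$. Hence $\pi$ is a smooth torus bundle on the open set swept out by the $T_m$.

Finally, suppose that the data depend smoothly on a parameter. The coordinates in (A) can be chosen to do so as well, by Moser's argument with parameters. All constants above depend only on bounds for finitely many derivatives of $\rho_0,\kappa,E$ and on positive lower bounds for $\rho_0$ and $\im\kappa$. They are therefore uniform in the parameter, which proves the last assertion. \qed

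\end{document}
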